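\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\GO}{\mathrm{GO}}
\newcommand{\GH}{\mathrm{GH}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\hite}{ht}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\title[Arithmetic hyperbolic homology spheres]{Arithmetic hyperbolic manifolds of large dimension are not rational homology spheres}
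\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Once $n$ is large, every arithmetic lattice in the isometry group of hyperbolic $n$-space has nonzero second Betti number. In particular, arithmetic hyperbolic rational homology spheres have bounded dimension. This was known for even dimensions, where the Euler characteristic is available. More generally, for even $j$ and large $n$ the $j$-th Betti number is at least $(c_jn^{j(j+1)/2})^d$, where $d$ is the degree of the ground field. We do not pass to a finite cover. The classes are theta lifts. We prove that they are nonzero by estimates that loosely resemble the box picture that Mark used to restrict the ground fields of reflective lattices.
\end{abstract}

\maketitle

\section{Introduction, statement of the main theorem}

A lattice $\Gamma$ in $\Isom(\Hy^n)$ has the same rational cohomology as the topological space $\Hy^n/\Gamma$. In low dimensions this space can be very simple. If $\Gamma$ is generated by reflections, it is a convex polyhedron. If $n=3$, it can be a closed manifold with the rational homology of a sphere.

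It is an old question whether a closed hyperbolic manifold of large dimension can be a rational homology sphere. For arithmetic manifolds of even dimension $n>4$, Emery showed that it cannot, because the Euler characteristic is never $2$ \cite{Emery}. In odd dimensions the Euler characteristic vanishes and gives no information. We know of no earlier result that excludes arithmetic rational homology spheres in even one odd dimension.

Write $b_j(\Gamma)=\dim H^j(\Gamma,\Q)$. Our main result is this.

\begin{theorem}\label{main}
For every even $j\geq2$ there are constants $n_j$ and $c_j>0$ with the following property. If $n\geq n_j$ and $\Gamma\subset\Isom(\Hy^n)$ is an arithmetic lattice whose ground field has degree $d$, then
\[
b_j(\Gamma)\geq\bigl(c_j\,n^{j(j+1)/2}\bigr)^d .
\]
\end{theorem}

The lattice may have torsion or cusps, and it may reverse orientation. It need not be a congruence group, and it may come from either a quadratic form or a quaternionic form. Taking $j=2$ gives the following.

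\begin{corollary}\label{spheres}
If $n\geq n_2$, no quotient of $\Hy^n$ by an arithmetic lattice has the rational homology of $S^n$ or of a point. In particular, there is no arithmetic hyperbolic rational homology $n$-sphere.
\end{corollary}

The constants can be computed from the proof, but we have not done so, and they would be large. Borcherds' reflection group in dimension $21$ \cite{Borcherds} shows that $n_2>21$. We prove nothing about small dimensions or about non-arithmetic lattices.

The difficulty is that $n_j$ must not depend on the field, the form, or the choice of $\Gamma$ in its commensurability class. Our way of dealing with this loosely resembles an idea from Mark's classification of the reflective lattices of rank $3$ over $\Z[\sqrt2]$ \cite{Mark}, which builds on work of Bugaenko \cite{Bugaenko}. At a thin part of a Coxeter polygon, geometry bounds certain algebraic integers and arithmeticity bounds their conjugates. These integers therefore lie in a box that is the same for all real quadratic fields. When the box has only trivial points, all lattices over the field are ruled out together.

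A general arithmetic group has no Coxeter polyhedron, and we work on the other side of the theta correspondence. To a point $\tau$ in a product of Siegel half spaces we attach a $\Gamma$-invariant harmonic $j$-form. Its squared norm is a sum over symplectic similitudes $\gamma$, and the term of $\gamma$ is small unless $\gamma$ has small denominators and nearly fixes $\tau$. A box of fixed size around the scalar matrices contains no other integral points. From this we deduce that the scalar terms dominate for most $\tau$ in a suitable ball.

Vinberg proved that there are no arithmetic reflection groups in dimension $\geq30$ \cite{Vinberg}. Nikulin \cite{Nikulin} and Agol, Belolipetsky, Storm and Whyte \cite{ABSW} proved that there are finitely many maximal ones. See \cite{Belolipetsky} for a survey, and \cite{GuoZheng,Mcleod} for recent work. Corollary \ref{spheres} says that a dimension bound like Vinberg's holds for all rationally acyclic arithmetic groups, whether or not they contain reflections. In dimension $3$, by contrast, there are infinite towers of arithmetic rational homology spheres \cite{CD,BE}.

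Nonzero classes on sufficiently deep congruence covers were constructed by Millson \cite{Millson}, Millson and Raghunathan \cite{MR}, and Li \cite{Li}. For their growth in towers see \cite{CM}, and for their relation to geodesic cycles see \cite{KM,BMM}. Li's paper is the closest to ours. Like him, we use the inner product formula of Rallis \cite{Rallis}, and our archimedean test function is that of Kudla and Millson \cite{KM}. Bruinier and Funke \cite{BF} used the same two tools to prove injectivity of the genus one lift for unimodular lattices. Our additions are a choice of finite test function that works for every $\Gamma$, including groups with similitudes that are not isometries, and estimates that are uniform in the field. Those estimates are in the spirit of the uniform counting in \cite{LM}, and of the arithmetic Margulis lemma of Fr\k{a}czyk, Hurtado and Raimbault, which is applied to reflection groups in \cite{FH}.

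Section \ref{background} collects background on arithmetic lattices, the Weil representation and $\p$-adic norms. Section \ref{bounds} chooses a lattice at each prime and proves the estimates. It uses no automorphic forms. Section \ref{detecting} constructs the harmonic forms and proves Theorem \ref{main}.

\section{Background}\label{background}

We fix $j=2r\geq2$, put $N=n+1$, and assume $N\geq 8j+8$. The letter $C$ stands for a positive constant that \textbf{depends only on $j$}. Its value may change from line to line.

\subsection{Arithmetic lattices}

Let $F$ be a totally real field of degree $d$, with adele ring $\A$. Absolute values on $F$ are normalized so that the product formula holds. Let $B$ be a quaternion algebra over $F$, possibly $M_2(F)$, with standard involution $a\mapsto\bar a$. Let $V$ be a right $B$-module with $\dim_FV=2N$, carrying a nondegenerate skew-Hermitian form $Q$:
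\[
Q(xa,yb)=\bar a\,Q(x,y)\,b,\qquad Q(y,x)=-\overline{Q(x,y)}.
\]
We write $G$ for its isometry group and $\GO$ for its group of $F$-rational similitudes. The multiplier of a similitude is denoted by $\mu$.

At each place $v$ where $B$ splits, fix an isomorphism $B_v\cong M_2(F_v)$. If $B=M_2(F)$ we use the obvious one. Otherwise we require only that a fixed maximal order go to the integral matrices at the finite places. Then $V_v=U_v^2$ for a quadratic space $U_v$ of dimension $N$, with
\[
\Trd Q(x,y)=(x_1,y_2)-(x_2,y_1),\qquad G(F_v)=O(U_v).
\]

For $n\geq8$, every arithmetic lattice $\Gamma\subset\Isom(\Hy^n)$ comes from such data in the following way \cite{Weil60,Borel}.
\begin{enumerate}
\item $B$ splits at every real place. At one real place $v_0$ the space $U_{v_0}$ has signature $(n,1)$ up to sign. At the others $U_v$ is definite.
\item $\Gamma$ is a subgroup of $\GO/F^\times$, commensurable with the image of the stabilizer in $G(F)$ of a lattice in $V$.
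\end{enumerate}
The ground field of $\Gamma$ is $F$. The groups defined by quadratic forms are those with $B=M_2(F)$. We fix $\Gamma$ from now on.

No real $U_v$ is isometric to its negative, so all multipliers are totally positive. Let $\Gamma_0$ be the kernel of
\[
\mu:\Gamma\to F^\times/F^{\times2}.
\]
It consists of the elements represented by isometries, and it has finite index.

\subsection{The dual group}\label{dual}

Let $W=V^j$, written as rows, with the symplectic form
\[
[x,y]=\sum_{i=1}^r\Trd\bigl(Q(x_i,y_{r+i})+Q(x_{r+i},y_i)\bigr).
\]
It is the sum of the Lagrangian subspaces $X=V^r\oplus0$ and $Y=0\oplus V^r$. We write a matrix $a\in M_j(B)$ in $r\times r$ blocks $a_{11},a_{12},a_{21},a_{22}$, and denote its conjugate transpose by $a^*$. Put $S=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and
\[
\GH=\{\gamma\in M_j(B):\gamma S\gamma^*=\mu(\gamma)S\text{ with }\mu(\gamma)\in F\text{ totally positive}\}.
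\]
Let $\cP=\GH/F^\times$, and let $H$ be the algebraic group defined by $\gamma S\gamma^*=S$. If $g\in\GO$ and $\gamma\in\GH$ have the same multiplier, then $x\mapsto gx\gamma^{-1}$ belongs to $\Sp(W)$.

At a real place we have $W_v=U_v^{2j}$. Fix a number $y>0$, to be specified in Section \ref{box}. Multiply the form on $U_v$ by $\pm y^{-1}$ so that its signature is $(n,1)$ or $(N,0)$. Compensate by multiplying the last $j$ coordinates by $y$ and by a signed permutation, so that $W_v$ becomes the tensor product of $U_v$ with the standard symplectic space $\R^{2j}$. We obtain an embedding
\[
\iota_v:M_j(B)\to M_{2j}(\R)
\]
that identifies $H(F_v)$ with $\Sp_{2j}(\R)$. Up to signed permutations of rows and columns, the blocks of $\iota_v(a)$ are $a_{11}$, $ya_{12}$, $y^{-1}a_{21}$ and $a_{22}$. For $\gamma\in\GH$ put
\[
\gamma_v=\iota_v(\gamma)/\sqrt{\mu(\gamma)_v}\in\Sp_{2j}(\R).
\]
Up to sign, this depends only on the class of $\gamma$ in $\cP$.

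\subsection{The Weil representation}

Our reference here is \cite{Weil64}. Let $\psi$ be the standard character of $\A/F$. There are unitary operators $\rho(w)$ on $L^2(X(\A))$, for $w\in W(\A)$, such that
\[
\rho(w)\rho(w')=\psi\bigl(\tfrac12[w,w']\bigr)\rho(w+w').
\]
Elements of $X(\A)$ act by translations and elements of $Y(\A)$ by characters. A unitary operator \emph{lies over} $s\in\Sp(W)(\A)$ if it conjugates each $\rho(w)$ to $\rho(sw)$. Such an operator exists and is unique up to a scalar. It preserves the Schwartz--Bruhat space, and it is the tensor product of an archimedean part and a finite part.

Over each rational $s$ lies exactly one operator that preserves the functional
\[
\theta(\phi)=\sum_{x\in X}\phi(x).
\]
When $s$ is $x\mapsto gx\gamma^{-1}$, we call this operator $\omega(g,\gamma)$. For example,
\begin{equation}\label{similitude}
\omega(g,\delta_g)\phi=\phi\circ g^{-1},\qquad\text{where }\ \delta_g=\begin{pmatrix}1&0\\0&\mu(g)\end{pmatrix}.
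\end{equation}
Let $\widetilde H$ be the group of operators lying over $H(\A)$. It is an extension of $H(\A)$ by the unit circle, and it contains $H(F)$ by way of $\gamma\mapsto\omega(1,\gamma)$. It commutes with the action $g\phi=\phi\circ g^{-1}$ of $G(\A)$. We write $\widetilde H_v$ and $\widetilde H_\infty$ for its local and archimedean versions.

A compact open subgroup of $W(\A_\fin)$, or of $W_\p$, is \emph{self-dual} if it is its own annihilator for $\psi([\ ,\ ])$.

\begin{lemma}\label{bessel}
Let $L,L'\subset W(\A_\fin)$ be self-dual. Let $\phi$ and $\phi'$ be unit vectors in $L^2(X(\A_\fin))$ that are common eigenvectors of $\rho(L)$ and of $\rho(L')$ respectively. Then
\[
|\ip{\phi,\phi'}|\leq[L:L\cap L']^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $w$ run over representatives of $L/(L\cap L')$. The vectors $\rho(w)\phi'$ are common eigenvectors of $\rho(L')$. Their systems of eigenvalues are distinct because $L'$ is self-dual, so they are orthonormal. Each has inner product of absolute value $|\ip{\phi,\phi'}|$ with $\phi$. Now apply Bessel's inequality.
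\end{proof}

\subsection{Lowest weight vectors}

The singular values of $h\in\Sp_{2j}(\R)$ have the form $e^{\pm t_1},\dots,e^{\pm t_j}$. Put
\[
\kappa(h)=\prod_{i=1}^j(\cosh t_i)^{-1}\leq1 .
\]
We recall some facts about the metaplectic double cover; see \cite{KV}. Let $c(h)$ be the matrix coefficient of the unit Gaussian in the Weil representation on $L^2(\R^j)$. Then $|c|^2=\kappa$, and a unit lowest weight vector of scalar weight $m/2$ has matrix coefficient $c^m$. If $U$ is positive definite of dimension $m$, the Gaussian on $U^j$ is a lowest weight vector of weight $m/2$. Its product with a $j\times j$ minor of the coordinate matrix, which is a pluriharmonic polynomial, is a lowest weight vector of weight $m/2+1$.

Let $\pi$ be the holomorphic discrete series of weight $N/2$, with unit lowest weight vector $u$. It is integrable because $N>4j$. At a real place $v$, the kernel of the double cover acts by $(-1)^N$ both in $\pi$ and on $L^2(U_v^j)$. So we can regard $\pi$ as a representation of $\widetilde H_v$ in which scalars act as themselves. By the Schur orthogonality relations,
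\[
P_v=\deg(\pi)\int_{H(F_v)}\overline{\ip{\pi(h)u,u}}\;h\,dh
\]
is the orthogonal projection of $L^2(U_v^j)$ onto the lowest weight vectors of the copies of $\pi$ in it. Put $P=\bigotimes_{v\mid\infty}P_v$. For $h\in\widetilde H_\infty$ we then have
\begin{equation}\label{coefficient}
|\ip{hP\phi,P\phi}|=\|P\phi\|^2\prod_{v\mid\infty}\kappa(h_v)^{N/2}.
\end{equation}

We view $\Hy^n$ as $\{z\in U_{v_0}:(z,z)=-1\}/\pm1$. Since $j$ is even, $\bigwedge^jT_z\Hy^n=\bigwedge^jz^\perp$ with no ambiguity of sign. For $\zeta=\zeta_1\wedge\dots\wedge\zeta_j$ in this space, define a Schwartz function on $\prod_{v\mid\infty}U_v^j$ as follows. Its factor at $v_0$ is the Kudla--Millson function
\[
\det\bigl((\zeta_a,x_b)\bigr)_{a,b}\ \exp\Bigl(-\pi\sum_{b=1}^j\bigl((x_b,x_b)+2(x_b,z)^2\bigr)\Bigr),
\]
and its other factors are the Gaussians. Call it $\phi_{z,\zeta}$, and extend the definition linearly in $\zeta$.

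\begin{lemma}\label{km}\leavevmode
\begin{enumerate}[(i)]
\item The function $\phi_{z,\zeta}$ is even, and $g\phi_{z,\zeta}=\phi_{gz,g\zeta}$ for $g\in\prod_{v\mid\infty}O(U_v)$.
\item If $\zeta_1,\dots,\zeta_j$ are orthonormal, then $P\phi_{z,\zeta}\neq0$.
\item If $\mathcal C$ is the Casimir element of $O(U_{v_0})$, then $P\mathcal C\phi=0$ for every Schwartz function $\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is clear from the definition.

For (ii), $P_v$ fixes the Gaussian when $v\neq v_0$. Split $U_{v_0}=z^\perp\oplus\R z$. The factor at $v_0$ is a lowest weight vector of weight $n/2+1$ tensored with the Gaussian of a negative line. Its normalized matrix coefficient is therefore $c^{n+2}\bar c=c^N|c|^2$. Its inner product with its image under $P_{v_0}$ is a positive multiple of $\int|c|^{2N+2}>0$.

For (iii), the suitably normalized Casimir elements of $O(U_{v_0})$ and $\Sp_{2j}(\R)$ act on Schwartz functions by operators that differ by a constant \cite{Howe}. This is an identity in the complex Weyl algebra, so the constant does not depend on the signature. Thus $P\mathcal C\phi=\lambda P\phi$, where $\lambda$ depends only on $N$ and $j$. In signature $(N,0)$ the Gaussian generates $\pi$ and is fixed by the orthogonal group. Hence $\lambda=0$.
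\end{proof}

\subsection{The inner product formula}

The vectors $P\phi$ need not be Schwartz functions, so $\theta$ cannot be applied to them. We use Poincar\'e series to define a substitute.

A \emph{test function} is a function $f=f_\infty f_\fin$ on $\widetilde H$ such that $f(\lambda h)=\bar\lambda f(h)$ for scalars $\lambda$, the factor $f_\fin$ is smooth with compact support, and $f_\infty$ is a two-sided translate of $\prod_v\overline{\ip{\pi(h_v)u,u}}$. For a Schwartz--Bruhat function $\phi$ put
\[
f*\phi=\int_{H(\A)}f(h)\,h\phi\,dh\in L^2(X(\A)).
\]
Let $\cD$ be the span of these vectors. It is stable under $G(\A)$ and $\widetilde H$. It contains $hP\phi_\infty\otimes\phi_\fin$ whenever $h\in\widetilde H_\infty$ and $\phi_\infty\otimes\phi_\fin$ is a Schwartz--Bruhat function.

Let $G'$ be the spin group of $V$, which acts through its map to $G$. Give $[G']=G'(F)\backslash G'(\A)$ its invariant probability measure, and put $[H]=H(F)\backslash H(\A)$. We use two known results.

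\begin{enumerate}
\item[(A)] For a test function $f$, the series $\sum_{\gamma\in H(F)}|f(\gamma h)|$ converges and is bounded in $h$. The Poincar\'e series $p_f(h)=\sum_\gamma f(\gamma h)$ is a translate of the conjugate of a holomorphic cusp form, and so decreases rapidly. See \cite[\S5]{BB}.
\item[(B)] For such cusp forms $p$ and for $g\in G'(\A)$, put
\[
\Theta(p,\phi)(g)=\int_{[H]}p(h)\,\theta(gh\phi)\,dh .
\]
This function is square integrable on $[G']$. The function $|\ip{h\phi,\phi'}|$ is integrable on $H(\A)$, and
\[
\int_{[G']}\Theta(p,\phi)\overline{\Theta(p',\phi')}
=\int_{H(\A)}\int_{[H]}p(h'h)\,\overline{p'(h')}\,\ip{h\phi,\phi'}\,dh'\,dh .
\]
This is Rallis' formula in the range where the Siegel Eisenstein series converges \cite{Rallis,Li}.
\end{enumerate}

Formula (B) is usually stated with $G$ in place of $G'$. The measure on $G(F)\backslash G(\A)$ enters its proof only through the Siegel--Weil formula for $V^j$. Weil proves that formula for any probability measure for which the theta integral converges and which is invariant under a suitable subgroup at one place \cite[Th\'eor\`eme 5]{Weil65}. At a split prime $\p$, the subgroup must be transitive on the linearly independent $2j$-tuples in $U_\p$ with any given Gram matrix, and the zero Gram matrix must occur.

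These conditions hold for the measure coming from $[G']$. The Witt index of $U_\p$ is at least $(N-4)/2\geq2j$. Each tuple is orthogonal to a nondegenerate subspace of dimension at least $N-4j\geq3$, on whose orthogonal group the determinant and spinor norm take all values. So $G'(F_\p)$ is transitive by Witt's theorem. Finally, $G'$ has $F$-rank at most one, so Weil's convergence criterion is satisfied.

\begin{lemma}\label{functional}
There is a linear functional $\vartheta$ on $\cD$ such that $\vartheta(g(f*\phi))=\Theta(p_f,\phi)(g)$. For $\Psi,\Psi'\in\cD$ it satisfies
\begin{equation}\label{rallis}
\int_{[G']}\vartheta(g\Psi)\,\overline{\vartheta(g\Psi')}\,dg=\sum_{\gamma\in H(F)}\ip{\omega(1,\gamma)\Psi,\Psi'}.
\end{equation}
For each $g\in\GO$, the operator $\omega(g,\delta_g)$ preserves $\cD$ and $\vartheta$.
\end{lemma}

\begin{proof}
Put $p=p_f$ and $p'=p_{f'}$ in (B). Unfolding $p_{f'}$ and expanding $p_f$ turns the right side into
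\[
\sum_{\gamma\in H(F)}\int_{H(\A)}\int_{H(\A)}f(\gamma h'h)\,\overline{f'(h')}\,\ip{h\phi,\phi'}\,dh'\,dh
=\sum_{\gamma\in H(F)}\ip{\gamma^{-1}(f*\phi),f'*\phi'}.
\]
This converges absolutely, since $\sum_\gamma|f(\gamma\,\cdot)|$ is bounded and the other two factors are integrable.

Suppose that $\sum_if_i*\phi_i=0$. By the formula just obtained, the continuous function $\sum_i\Theta(p_{f_i},\phi_i)$ has norm zero on $[G']$, so it vanishes at $1$. Therefore $\vartheta(f*\phi)=\Theta(p_f,\phi)(1)$ defines a linear functional. Since $g(f*\phi)=f*(g\phi)$, the first assertion and \eqref{rallis} follow.

Let $t=\omega(g,\delta_g)$. Conjugation by $t$ preserves $\widetilde H$, its subgroup $H(F)$, and Haar measure. It is inner on $\widetilde H_\infty$ because $\mu(g)$ is totally positive. So $f^t(h)=f(t^{-1}ht)$ is a test function, and $t(f*\phi)=f^t*(t\phi)$. Since $\theta\circ t=\theta$, the substitution $h\mapsto tht^{-1}$ gives $\Theta(p_{f^t},t\phi)(1)=\Theta(p_f,\phi)(1)$.
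\end{proof}

\subsection{Norms at finite places}\label{norms}

Let $\p$ be a prime of $F$ with residue field of order $q$. If $B$ splits at $\p$, put
\[
D=F_\p,\quad E=U_\p,\quad e=1.
\]
Otherwise put
\[
D=B_\p,\quad E=V_\p,\quad e=2.
\]
In both cases $D$ is a division algebra with residue field of order $q^e$. The right $D$-space $E$ has dimension $m=N/e$ and carries a form $Q_E$. We have $W_\p=E^{2j/e}$ and $M_j(B_\p)=M_{2j/e}(D)$. Normalize the valuation by $\val(D^\times)=\Z$. Then $|a|=q^{-\val(a)/e}$ extends the absolute value of $F_\p$.

A \emph{norm} on $E$ is a function of the form
\[
\alpha\Bigl(\sum e_ix_i\Bigr)=\min_i\,(a_i+\val x_i),
\]
where $(e_i)$ is a basis and the $a_i$ are real. We say that this basis splits $\alpha$. The multiset of the $a_i$ modulo $\Z$ depends only on $\alpha$. Any two norms have a common splitting basis. The norms form the extended building of $GL_D(E)$, so a group of isometries of this space with a bounded orbit has a fixed point. See \cite{BT}. The same facts hold for left $D$-spaces.

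The dual norm is
\[
\alpha^\#(x)=\inf_{x'\neq0}\bigl(\val Q_E(x,x')-\alpha(x')\bigr).
\]
It is split by the dual basis, with values $-a_i$. Thus duality is an isometric involution of the building.

\begin{lemma}\label{fixed}
For each $\p$ there is a norm $\alpha=\alpha^\#$ on $E$ such that
\begin{equation}\label{shift}
\alpha(gx)=\alpha(x)+\tfrac12\val\mu(g)
\end{equation}
for every $g\in\GO$ representing an element of $\Gamma$. For almost all $\p$ it can be taken to be the integer valued norm defined by a fixed lattice in $V$.
\end{lemma}

\begin{proof}
The formula $(g\alpha)(x)=\alpha(g^{-1}x)+\frac12\val\mu(g)$ defines an isometric action of $\GO/F^\times$ that commutes with duality. Fix a lattice in $V$ that is stable under the maximal order. Its norm at $\p$ is fixed by a finite index subgroup of $\Gamma$. So the group generated by $\Gamma$ and duality has a finite orbit, and hence a fixed point. For almost all $\p$ the lattice is unimodular and is preserved by representatives of a finite set of generators of $\Gamma$. Then its norm is already a fixed point.
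\end{proof}

\section{Getting uniform bounds}\label{bounds}

By \eqref{rallis}, \eqref{coefficient} and Lemma \ref{bessel}, we will have to estimate a sum over $\cP$. Each term is a power of $\kappa$ divided by the square root of a lattice index. We first bound the index in terms of a height, and then count the elements of bounded height.

\subsection{A lattice at each prime}

Given $y_\p>0$, define for $a\in M_j(B_\p)$
\[
\|a\|_\p=\max\bigl(|a_{11}|,\ y_\p|a_{12}|,\ y_\p^{-1}|a_{21}|,\ |a_{22}|\bigr).
\]
Here the absolute value of a block is the largest absolute value of its entries in $D$. This is the operator norm on the row space $D^{2j/e}$ for a weighted maximum norm, with one weight on each half of the coordinates. In particular it is submultiplicative. For $\gamma\in\GH$ put
\[
\hite_\p(\gamma)=\|\gamma\|_\p\,|\mu(\gamma)|_\p^{-1/2}.
\]
This is a submultiplicative function on $\cP$. We have $\gamma^{-1}=\mu(\gamma)^{-1}S\gamma^*S$ and $\|S\gamma^*S\|_\p=\|\gamma\|_\p$. It follows that
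\[
\hite_\p(\gamma^{-1})=\hite_\p(\gamma)\geq1 .
\]

\begin{lemma}\label{lattice}
For each $\p$ there are a number $y_\p>0$ and a self-dual lattice $L_\p\subset W_\p$, equal to the sum of its intersections with $X_\p$ and $Y_\p$, such that the following hold.
\begin{enumerate}[(i)]
\item For almost all $\p$, we have $y_\p=1$ and $L_\p$ is the completion of a fixed lattice in $W$.
\item Every isometry representing an element of $\Gamma_0$ preserves $L_\p$.
\item If $g\in\GO$ represents an element of $\Gamma$, and $\gamma\in\GH$ has the same multiplier, then
\[
[L_\p:L_\p\cap gL_\p\gamma^{-1}]\geq\hite_\p(\gamma)^{N/4}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\alpha$ from Lemma \ref{fixed}, with splitting basis $e_1,\dots,e_m$ and values $a_1,\dots,a_m$. Write $E_{\geq s}$ for the lattice $\{\alpha\geq s\}$, and define $E_{>s}$ similarly. Under the pairing given by $\psi$ and the reduced trace of $D$, the annihilator of the valuation ring is $\{\val\geq-k\}$ for some integer $k$. Put $\sigma=(k+1)/2$. Using the dual basis and $\alpha=\alpha^\#$, we see that the annihilator of $E_{\geq s}$ in $E$ is $E_{>-s-2\sigma}$.

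Let $Z$ be the multiset $\bigcup_i(-\sigma-a_i+\Z)$. Put $T=\frac12$ if some $g$ representing an element of $\Gamma$ has $\val\mu(g)$ odd, and put $T=1$ otherwise. By \eqref{shift}, the basis $(ge_i)$ also splits $\alpha$, with values $a_i+\frac12\val\mu(g)$. So $Z$ has period $T$, with $mT$ points in each period.

Choose $b\in(0,T/2)$ such that the set $\Sigma=\pm b+T\Z$ misses $Z$, and put
\[
L_\p=(E_{\geq-\sigma-b})^{j/e}\oplus(E_{\geq-\sigma+b})^{j/e}.
\]
The norm $\alpha$ does not take the values $-\sigma\pm b$, so $L_\p$ is self-dual. Part (ii) follows from \eqref{shift}.

The set $\Sigma$ cuts $\R$ into intervals of two alternating kinds, and intervals of the same kind are translates by $T\Z$. For one of the kinds, each interval contains at least $mT/2$ points of $Z$. Every $s\in\Sigma$ is an endpoint of exactly one interval of the \emph{other} kind. Let $\lambda(s)$ be the midpoint of that interval. The map $\lambda$ is nondecreasing and commutes with translation by $T$. For $s<s'$ in $\Sigma$,
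\begin{equation}\label{crossing}
\#\bigl(Z\cap(s,s')\bigr)\geq\frac m2\bigl(\lambda(s')-\lambda(s)\bigr).
\end{equation}

On the row space $D^{2j/e}$ define a norm by $\beta(\xi)=\min_l(\val\xi_l\pm b)$, with the plus sign on the first half of the coordinates. Then $\lambda\circ\beta$ is a norm, and it is split by every basis that splits $\beta$. Choose $y_\p$ so that $\|\cdot\|_\p$ is the operator norm for $q^{-\lambda(\beta(\xi))/e}$.

For almost all $\p$ we have $a_i=0$, $\sigma=\frac12$ and $T=1$. There we take $b=\frac14$, so that $\lambda(\pm b)=0$. This proves (i).

Now let $g$ and $\gamma$ be as in (iii). Put $L'=gL_\p\gamma^{-1}$ and
\[
\beta'(\xi)=\beta(\xi\gamma)-\tfrac12\val\mu(\gamma).
\]
On nonzero rows, both $\beta$ and $\beta'$ take values in $\Sigma$. Write an element of $W_\p$ as $x=\sum e_i\xi^{(i)}$, where the $\xi^{(i)}$ are rows. Then $x\in L_\p$ if and only if
\[
a_i+\beta(\xi^{(i)})\geq-\sigma\quad\text{for all }i.
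\]
By \eqref{shift}, the same condition with $\beta'$ in place of $\beta$ describes $L'$.

Choose a basis $(w_l)$ that splits both $\beta$ and $\beta'$, with values $s_l$ and $s_l'$. Both lattices are direct sums of their intersections with the spaces $e_iDw_l$. In such a space they are the ideals of valuations $\lceil-\sigma-a_i-s_l\rceil$ and $\lceil-\sigma-a_i-s'_l\rceil$. For fixed $l$, the absolute differences of these integers add up to the number of points of $Z$ between $s_l$ and $s_l'$. By \eqref{crossing} and $em=N$,
\[
[L_\p:L_\p\cap L']\,[L':L_\p\cap L']\geq q^{N\Delta/2},\qquad\Delta=\max_l|\lambda(s_l)-\lambda(s_l')|.
\]
The two indices are equal, because symplectic maps preserve volume. Finally,
\[
\lambda(\beta'(\xi))=\lambda(\beta(\xi\gamma))-\tfrac12\val\mu(\gamma),
\]
and $(w_l)$ splits both $\lambda\circ\beta$ and $\lambda\circ\beta'$. Hence $\hite_\p(\gamma)\leq q^{\Delta/e}\leq q^\Delta$, and (iii) follows.
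\end{proof}

\subsection{The box picture}\label{box}

We now choose the number $y$ of Section \ref{dual} so that
\begin{equation}\label{balance}
y^d\prod_\p y_\p=1 .
\end{equation}
For a real matrix, $\|\cdot\|$ is the Euclidean operator norm. For $\gamma\in\cP$ put
\[
\hite_\fin(\gamma)=\prod_\p\hite_\p(\gamma),\qquad\hite(\gamma)=\hite_\fin(\gamma)\prod_{v\mid\infty}\|\gamma_v\|.
\]
Every factor is at least $1$. We measure how far a matrix $a$ is from being scalar by
\[
a^0=2j\,a-\tr(a)\cdot1,
\]
where $\tr$ is the reduced trace. The next lemma says that a small box around the scalars has no other points of small denominator.

\begin{lemma}[empty box]\label{empty}
If $\gamma\in\cP$ is not the identity, then
\[
\prod_{v\mid\infty}\|\gamma_v^0\|\geq2^{-d}\,\hite_\fin(\gamma)^{-1}.
\]
\end{lemma}

\begin{proof}
We claim that every nonzero $a\in M_j(B)$ satisfies
\[
\prod_{v\mid\infty}\|\iota_v(a)\|\ \prod_\p\|a\|_\p\geq2^{-d}.
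\]
Choose a nonzero entry $x\in B$ of $a$. Let $|x|_v$ be the largest absolute value of a matrix entry of $x$ if $B_v$ is split, and the absolute value of $x$ otherwise. By \eqref{balance}, the weights attached to the position of $x$ have product $1$. So the left side is at least $\prod_v|x|_v$, taken over all places.

If $B=M_2(F)$, apply the product formula to a nonzero matrix entry of $x$. If $B$ is a division algebra, apply it to $\Nrd x\neq0$. We have $|\Nrd x|_v\leq|x|_v^2$ at finite places and $|\Nrd x|_v\leq2|x|_v^2$ at real places. The claim follows in both cases.

Now take $a=\gamma^0\neq0$. We have $\|\gamma^0\|_\p\leq\|\gamma\|_\p$. Dividing the factor at each place by $|\mu(\gamma)|_v^{1/2}$ does not change the product, and gives the lemma.
\end{proof}

\begin{lemma}[counting boxes]\label{count}
Let $A=16j^2+2$. Then
\[
\sum_{\gamma\in\cP}\hite(\gamma)^{-A}\leq C^d .
\]
\end{lemma}

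\begin{proof}
By summing over dyadic ranges, it is enough to show for $R\geq1$ that at most $C^dR^{A-1}$ elements have height at most $R$. Choose a representative in $\GH$ for each of them, and put $\epsilon=R^{-2/d}/(16j)$.

First sort these elements by the integers $l_v\geq0$ for which $2^{l_v}\leq\|\gamma_v\|<2^{l_v+1}$. Since $\sum l_v\leq\log_2R$, there are at most $2^dR$ possibilities.

Fix the $l_v$. Cover the ball of radius $2^{l_v+1}$ in $M_{2j}(\R)$ by at most $(C4^{l_v}/\epsilon)^{4j^2}$ cubes of diameter at most $2^{-l_v-1}\epsilon$. Taking products over $v$ gives at most $(C^dR^4)^{4j^2}$ boxes.

Suppose that $\gamma$ and $\gamma'$ lie in the same box, and put $\gamma''=\gamma^{-1}\gamma'$. A symplectic matrix has the same norm as its inverse, so $\|\gamma''_v-1\|\leq\epsilon$ for all real $v$. Thus
\[
\prod_{v\mid\infty}\|(\gamma''_v)^0\|\leq(4j\epsilon)^d=4^{-d}R^{-2}.
\]
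Also $\hite_\fin(\gamma'')\leq R^2$. By Lemma \ref{empty}, $\gamma''$ is the identity of $\cP$. So each box holds at most one element.
\end{proof}

\subsection{Most points are not thin}

Let $\mathfrak H$ be the Siegel upper half space of degree $j$. For $\tau=\tau_1+i\tau_2\in\mathfrak H$ put
\[
m_\tau=\begin{pmatrix}\tau_2^{1/2}&\tau_1\tau_2^{-1/2}\\0&\tau_2^{-1/2}\end{pmatrix}\in\Sp_{2j}(\R).
\]
Fix a closed Euclidean ball $\Omega\subset\mathfrak H$ centered at $i\cdot1$, depending only on $j$. Give it Lebesgue measure of total mass $1$.

\begin{lemma}\label{real}
Suppose $N$ is large in terms of $j$. Let $h\in\Sp_{2j}(\R)$ and $\tau,\tau'\in\Omega$. Then
\begin{enumerate}[(i)]
\item $\kappa(m_{\tau'}^{-1}hm_\tau)\leq C\|h\|^{-1}$;
\item $\int_\Omega\kappa(m_{\tau'}^{-1}hm_\tau)^{N/4}\,d\tau'\leq CN^{-j(j+1)/2}$;
\item $\int_\Omega\kappa(m_\tau^{-1}hm_\tau)^{N/4}\,d\tau\leq CN^{-1/8}\|h^0\|^{-1/4}$ if $h\neq\pm1$.
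\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $\kappa(h)\leq2\|h\|^{-1}$ and $\Omega$ is compact.

For (ii), the measure on $\Omega$ is at most a constant times the invariant measure on $\mathfrak H$. In polar coordinates about the point $h\tau$, the integral is therefore at most
\[
C\int_{\R^j}\prod_i(\cosh t_i)^{-N/4}\,|\sinh2t_i|\ \prod_{i<l}|\sinh(t_i-t_l)\sinh(t_i+t_l)|\,dt .
\]
The product of the $j^2$ hyperbolic sines is at most $C|t|^{j^2}\prod_i(\cosh t_i)^{2j}$. The region $|t|\leq1$ contributes at most $C\int|t|^{j^2}e^{-N|t|^2/C}dt\leq CN^{-(j^2+j)/2}$. The rest is exponentially small in $N$.

For (iii), attach to a real $2j\times2j$ matrix $a$ the polynomial
\[
R_a(\tau)=\begin{pmatrix}1&-\tau\end{pmatrix}a\begin{pmatrix}\tau\\1\end{pmatrix}=a_{11}\tau+a_{12}-\tau a_{21}\tau-\tau a_{22}.
\]
It is linear in $a$. If it vanishes for all symmetric $\tau$, then $a_{12}=a_{21}=0$, and $a_{11}=a_{22}$ commutes with every symmetric matrix. So $R_a=0$ exactly when $a$ is scalar. Norms on a finite dimensional space are equivalent, so
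\[
\|a^0\|\leq C\max_\Omega\|R_a\| .
\]
For a nonzero real polynomial of degree at most $2$ on a ball, the proportion of the ball where its absolute value is at most $\epsilon$ times its maximum is at most $C\epsilon^{1/2}$. This is the Remez inequality in several variables \cite{BG}. Applying it to the largest real or imaginary part of an entry of $R_h$ gives
\begin{equation}\label{remez}
\int_\Omega\|R_h(\tau)\|^{-1/4}\,d\tau\leq C\|h^0\|^{-1/4}.
\end{equation}

Put $h'=m_\tau^{-1}hm_\tau$, with singular values $e^{\pm t_i}$. Multiplying out shows that
\[
R_h(\tau)=\tau_2^{1/2}R_{h'}(i\cdot1)\,\tau_2^{1/2}.
\]
Multiplying $h'$ on either side by an orthogonal symplectic matrix multiplies $R_{h'}(i\cdot1)$ by a unitary matrix. So we can compute the singular values of $R_{h'}(i\cdot1)$ with $h'$ diagonal, and they are $2|\sinh t_i|$. Thus
\[
\kappa(h')^{-2}\geq1+\sum_i\sinh^2t_i\geq1+\|R_h(\tau)\|^2/C .
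\]
By Bernoulli's inequality,
\[
\kappa(h')^{N/4}\leq\bigl(1+N\|R_h(\tau)\|^2/C\bigr)^{-1}\leq CN^{-1/8}\|R_h(\tau)\|^{-1/4}.
\]
Now use \eqref{remez}.
\end{proof}

\subsection{Results of this section}

For $\gamma\in\cP$ and $\tau,\tau'\in\Omega^d$, with coordinates indexed by the real places, put
\[
w_\gamma(\tau,\tau')=\hite_\fin(\gamma)^{-N/8}\prod_{v\mid\infty}\kappa\bigl(m_{\tau'_v}^{-1}\gamma_vm_{\tau_v}\bigr)^{N/2}.
\]

\begin{theorem}[Uniform bounds]\label{uniform}
If $N$ is large in terms of $j$, then
\begin{align}
\sum_{\gamma\in\cP}w_\gamma(\tau,\tau')&\leq C^d,\label{u1}\\
\int_{\Omega^d}\sum_{\gamma\in\cP}w_\gamma(\tau,\tau')\,d\tau'&\leq\bigl(CN^{-j(j+1)/2}\bigr)^d,\label{u2}\\
\int_{\Omega^d}\sum_{\gamma\neq1}w_\gamma(\tau,\tau)\,d\tau&\leq\bigl(CN^{-1/8}\bigr)^d.\label{u3}
\end{align}
\end{theorem}

\begin{proof}
We may assume $N\geq8(A+1)$. Then $\kappa^{N/2}\leq\kappa^A\kappa^{N/4}$, and Lemma \ref{real}(i) gives
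\[
w_\gamma(\tau,\tau')\leq C^d\,\hite(\gamma)^{-A}\cdot\hite_\fin(\gamma)^{-1}\prod_{v\mid\infty}\kappa\bigl(m_{\tau'_v}^{-1}\gamma_vm_{\tau_v}\bigr)^{N/4}.
\]
Consider the expression after the dot. It is at most $1$. By Lemma \ref{real}(ii), its integral over $\tau'$ is at most $(CN^{-j(j+1)/2})^d$. If $\gamma\neq1$, then by Lemmas \ref{real}(iii) and \ref{empty} its integral over $\tau=\tau'$ is at most
\[
\hite_\fin(\gamma)^{-1}\bigl(CN^{-1/8}\bigr)^d\bigl(2^d\hite_\fin(\gamma)\bigr)^{1/4}\leq\bigl(CN^{-1/8}\bigr)^d .
\]
In each case we finish by summing over $\gamma$ with Lemma \ref{count}.
\end{proof}

\section{Detecting cohomology}\label{detecting}

For complex valued forms on $\Hy^n$ that are invariant under a common lattice, $\ip{\eta,\eta'}$ will denote the mean value of their pointwise inner product over the quotient. It does not change when the lattice is replaced by a finite index subgroup.

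On a hyperbolic manifold of finite volume, the square integrable harmonic $j$-forms inject into cohomology when $j<(n-1)/2$. This is Hodge theory in the compact case, and is proved in \cite{MP} when there are cusps. Passing to a torsion-free normal subgroup of finite index and taking invariants gives the same statement for $\Gamma$. So it is enough to find many $\Gamma$-invariant harmonic forms of finite norm.

\subsection{Harmonic forms}

For $h\in\widetilde H_\infty$ and a Schwartz--Bruhat function $\phi$ on $X(\A_\fin)$, define a $j$-form on $\Hy^n$ by
\[
\eta[h,\phi](z,\zeta)=\vartheta\bigl(hP\phi_{z,\zeta}\otimes\phi\bigr).
\]

Let $g\in\GO$. At a real place, $g/\sqrt{\mu(g)_v}$ lies in $O(U_v)$. Let $g_\infty$ be the tuple of these isometries. We can factor the operator \eqref{similitude} as
\[
\omega(g,\delta_g)=g_\infty h_g\otimes t_g .
\]
Here $h_g\in\widetilde H_\infty$ lies over the tuple of matrices $(\delta_g)_v$, and $t_g$ is a unitary operator lying over $x\mapsto gx\delta_g^{-1}$ at the finite places. When $g$ is an isometry we take $h_g=1$ and $t_g\phi=\phi\circ g^{-1}$.

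Fix a point $z_0\in\Hy^n$ and an orthonormal basis of $z_0^\perp$. Let $\zeta$ run over the resulting basis of $\bigwedge^jz_0^\perp$, and abbreviate $P\phi_{z_0,\zeta}$ to $\Psi_\zeta$.

\begin{lemma}\label{forms}\leavevmode
\begin{enumerate}[(i)]
\item For $g\in\GO$ we have $g_*\eta[h,\phi]=\eta[h_gh,t_g\phi]$. In particular, $\eta[h,\phi]$ is invariant under the stabilizer of $\phi$ in $G(F)$.
\item The form $\eta[h,\phi]$ is harmonic.
\item It has finite norm, and
\[
\ip{\eta[h,\phi],\eta[h',\phi']}=\sum_{\gamma\in H(F)}\sum_\zeta\ip{\omega(1,\gamma)(h\Psi_\zeta\otimes\phi),\,h'\Psi_\zeta\otimes\phi'}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{km}(i), the operator $\omega(g,\delta_g)$ takes $hP\phi_{z,\zeta}\otimes\phi$ to $h_ghP\phi_{gz,g\zeta}\otimes t_g\phi$. It preserves $\vartheta$ by Lemma \ref{functional}. This proves (i).

When the form is lifted to $G'(F_{v_0})$, its components are the functions
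\[
g\mapsto\vartheta\bigl(g(h\Psi_\zeta\otimes\phi)\bigr).
\]
Each is an integral $\Theta(p_f,\phi_{z_0,\zeta}\otimes\phi)$. We may differentiate under the integral sign, because $p_f$ decreases rapidly and theta series have moderate growth. The Casimir element therefore annihilates these functions, by Lemma \ref{km}(iii). By Kuga's lemma \cite[II.2]{BW}, so does the Laplacian. This proves (ii).

Let $K$ be a compact open subgroup of $G'(\A_\fin)$ that fixes $\phi$ and $\phi'$. By strong approximation, $[G']/K$ is the quotient of $\prod_{v\mid\infty}G'(F_v)$ by $G'(F)\cap K$. On this quotient the function
\[
\sum_\zeta\vartheta\bigl(g(h\Psi_\zeta\otimes\phi)\bigr)\,\overline{\vartheta\bigl(g(h'\Psi_\zeta\otimes\phi')\bigr)}
\]
is the inner product of the two forms at the point $gz_0$. So (iii) follows from \eqref{rallis}.
\end{proof}

\subsection{Averaging over $\Gamma$}

Let $L=\prod L_\p$ be given by Lemma \ref{lattice}. Let $\phi_L$ be the characteristic function of $L\cap X(\A_\fin)$, scaled to have norm $1$. Since $L$ is self-dual and splits along $X$ and $Y$, the vector $\phi_L$ is a common eigenvector of $\rho(L)$.

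Lift the map $\tau\mapsto(m_{\tau_v})_v$ continuously to a map $\tau\mapsto\tilde m_\tau$ from $\Omega^d$ to $\widetilde H_\infty$, and put
\[
\eta_\tau=\eta[\tilde m_\tau,\phi_L].
\]
By Lemmas \ref{lattice}(ii) and \ref{forms}(i), this form is $\Gamma_0$-invariant. Choose a set $\mathcal R\subset\GO$ of representatives for $\Gamma/\Gamma_0$ with $1\in\mathcal R$. Then
\[
\xi_\tau=\sum_{g\in\mathcal R}g_*\eta_\tau
\]
is a $\Gamma$-invariant harmonic form of finite norm. The number $M=\sum_\zeta\|\Psi_\zeta\|^2$ is positive by Lemma \ref{km}(ii). Define
\[
K(\tau,\tau')=\frac{\ip{\xi_\tau,\xi_{\tau'}}}{2M\,[\Gamma:\Gamma_0]} .
\]
We have no bound on the index $[\Gamma:\Gamma_0]$. The next lemma does not need one, because different cosets contribute different elements of $\cP$.

\begin{lemma}\label{gram}
For $\tau,\tau'\in\Omega^d$ we have
\[
|K(\tau,\tau')|\leq\sum_{\gamma\in\cP}w_\gamma(\tau,\tau'),\qquad
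|K(\tau,\tau)-1|\leq\sum_{\gamma\neq1}w_\gamma(\tau,\tau).
\]
\end{lemma}

\begin{proof}
The inner product is $\Gamma$-invariant, so Lemma \ref{forms} gives
\begin{align*}
2M\,K(\tau,\tau')&=\sum_{g\in\mathcal R}\ip{g_*\eta_\tau,\eta_{\tau'}}\\
&=\sum_{g\in\mathcal R}\ \sum_{\gamma_0\in H(F)}\ \sum_\zeta
\ip{\omega(1,\gamma_0)(h_g\tilde m_\tau\Psi_\zeta\otimes t_g\phi_L),\ \tilde m_{\tau'}\Psi_\zeta\otimes\phi_L}.
\end{align*}
Fix $(g,\gamma_0)$ and put $\gamma=\gamma_0\delta_g$. This element of $\GH$ has the same multiplier as $g$. The sum over $\zeta$ is the product of an archimedean factor and a finite factor.

By \eqref{coefficient}, the archimedean factor has absolute value
\[
M\prod_{v\mid\infty}\kappa\bigl(m_{\tau'_v}^{-1}\gamma_vm_{\tau_v}\bigr)^{N/2}.
\]
The finite factor is $\ip{t\phi_L,\phi_L}$, where $t$ is a unitary operator lying over $x\mapsto gx\gamma^{-1}$. The vector $t\phi_L$ is a common eigenvector of $\rho(gL\gamma^{-1})$. So Lemmas \ref{bessel} and \ref{lattice}(iii) give
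\[
|\ip{t\phi_L,\phi_L}|\leq\hite_\fin(\gamma)^{-N/8}.
\]
Thus the term of $(g,\gamma_0)$ has absolute value at most $Mw_\gamma(\tau,\tau')$.

The class of $\gamma$ in $\cP$ determines $\mu(g)$ up to squares, and hence determines $g\in\mathcal R$. It then determines $\gamma_0$ up to sign. So each element of $\cP$ occurs at most twice, which proves the first inequality.

The identity of $\cP$ comes exactly from $g=1$ and $\gamma_0=\pm1$. The operator $\omega(1,-1)$ takes $\phi(x)$ to $\phi(-x)$. It fixes $\tilde m_\tau\Psi_\zeta\otimes\phi_L$, because $\phi_{z_0,\zeta}$ and $\phi_L$ are even. This step depends on $j$ being even. When $\tau=\tau'$, each of these two terms is therefore equal to $M$. This proves the second inequality.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The forms $\xi_\tau$ span an inner product space of dimension $s\leq b_j(\Gamma)$. On this space consider the positive semidefinite operator
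\[
\mathcal T\xi=\frac1{2M\,[\Gamma:\Gamma_0]}\int_{\Omega^d}\ip{\xi,\xi_\tau}\,\xi_\tau\,d\tau .
\]
Choose $n_j$ so large that for $n\geq n_j$ all the preceding results apply and the quantity $CN^{-1/8}$ in \eqref{u3} is at most $\frac12$. This choice depends only on $j$. By Lemma \ref{gram} and \eqref{u3},
\[
\tr\mathcal T=\int_{\Omega^d}K(\tau,\tau)\,d\tau\geq\frac12 .
\]
By Lemma \ref{gram}, \eqref{u1} and \eqref{u2},
\[
\tr\mathcal T^2=\int_{\Omega^d}\int_{\Omega^d}|K(\tau,\tau')|^2\,d\tau'\,d\tau\leq\bigl(CN^{-j(j+1)/2}\bigr)^d .
\]
The Cauchy--Schwarz inequality, applied to the eigenvalues of $\mathcal T$, gives $(\tr\mathcal T)^2\leq s\tr\mathcal T^2$. Hence
\[
b_j(\Gamma)\geq s\geq\frac14\Bigl(\frac{N^{j(j+1)/2}}{C}\Bigr)^d\geq\Bigl(\frac{n^{j(j+1)/2}}{4C}\Bigr)^d ,
\]
and the theorem holds with $c_j=1/(4C)$. \qed

\end{document}
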